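\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\KK}{\mathbb K}
\newcommand{\VV}{\mathbb V}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\UU}{\mathcal U}
\newcommand{\BB}{\mathbf B}
\newcommand{\bw}{\mathbf w}
\newcommand{\by}{\mathbf y}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fI}{\mathfrak i}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fp}{\mathfrak p}
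\newcommand{\fq}{\mathfrak q}
\newcommand{\pr}[2]{\langle #1\,|\,#2\rangle}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\md}{mod}

\begin{document}
\title[$K$-theory of prime factors of quantum groups]
{On the $K$-theory of the prime factors of quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected, simply connected, complex simple algebraic group and let $q\in\C^*$ not be a root of unity. The orbit method matches the primitive ideals of the quantum function algebra $R_q[G]$ with the symplectic leaves of $G$. We prove that it also matches their $K$-theories. The finitely generated modules over a primitive factor of $R_q[G]$ have the same Grothendieck group, and the same higher $K$-groups with finite coefficients, as the coherent sheaves on the closure of the corresponding leaf. The same holds for all prime and semiprime factors, compatibly with inclusions of ideals and with no restriction on singularities. Consequently the Euler characteristic of a leaf closure, and its topological $K$-homology with finite coefficients, are Morita invariants of the corresponding primitive factor. We also show that the comparison does not extend naturally to the higher $K$-groups with integral coefficients.
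\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The ring theory of the quantum function algebras $R_q[G]$ has long been guided by the orbit method, that is, by the expectation that their ideals reflect the geometry of the standard Poisson structure on $G$. Hodges and Levasseur \cite{HL} and Joseph \cite{J} put the primitive ideals in bijection with the symplectic leaves. Yakimov \cite{Y} computed the centers that govern this bijection, made it torus equivariant, and conjectured that it is a homeomorphism. Work on that conjecture includes \cite{BG2,Fr}.

A homeomorphism only compares ideals. It does not say whether the algebra $R_q[G]/J$ attached to a leaf $S$ resembles the variety $\ol S$. In this paper we show that it does, in the sense of algebraic $K$-theory.

To state the results we need some notation. Let $G$ be a connected, simply connected, complex simple algebraic group with Weyl group $W$, and let $q\in\C^*$ not be a root of unity. For $\bw=(w_+,w_-)\in W\times W$, let $G^\bw=B_+w_+B_+\cap B_-w_-B_-$ be the double Bruhat cell and $\Prim_\bw R_q[G]$ the corresponding stratum of primitive ideals. For a left noetherian ring $A$, we write $K'(A)$ for the $K$-theory spectrum of the abelian category $\md A$ of finitely generated left $A$-modules. Its homotopy groups are $K'_j(A)$, and those of $K'(A)/n$ are $K'_j(A;\Z/n)$. For a variety we use coherent sheaves.

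\begin{theorem}\label{t1}
Let $\bw\in W\times W$, let $J\in\Prim_\bw R_q[G]$, and let $\ol S$ be the Zariski closure in $G$ of a symplectic leaf $S\subseteq G^\bw$. Then
\[
K'_0(R_q[G]/J)\cong K'_0(\ol S)\quad\text{and}\quad
K'_j(R_q[G]/J;\Z/n)\cong K'_j(\ol S;\Z/n)
\]
for all $j\ge0$ and $n\ge2$.
\end{theorem}

Both sides are singular in general, since they carry the singularities of Schubert varieties. Theorem \ref{t1} is a special case of the following result, which treats all closed subsets of the prime spectrum at once.

\begin{theorem}\label{t2}
There is a linear isomorphism $\C[G]\to R_q[G]$, $f\mapsto f_q$, which maps the Poisson prime ideals bijectively onto the prime ideals, and the ideals of the closures of the leaves in $G^\bw$ onto $\Prim_\bw R_q[G]$. For every radical Poisson ideal $\fa$ of $\C[G]$ the following hold.

{\rm(i)} There is an isomorphism $K'_0(\C[G]/\fa)\cong K'_0(R_q[G]/\fa_q)$. It takes the class of $\C[G]/\fb$ to the class of $R_q[G]/\fb_q$ for all radical Poisson ideals $\fb\supseteq\fa$.

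{\rm(ii)} For all $n\ge2$ there is an equivalence of spectra
\[
K'(\C[G]/\fa)/n\simeq K'(R_q[G]/\fa_q)/n .
\]

These maps are natural with respect to inclusions of radical Poisson ideals.
\end{theorem}

The first assertion says in particular that the two spectra are homeomorphic, as predicted in \cite{HL} and \cite[Conjecture 4.7]{Y}. For us this is a preliminary step, and the contribution claimed here is the comparison of $K$-theories.

By Theorem \ref{t1}, a primitive factor determines invariants of the \emph{Euclidean} topology of its leaf closure.

\begin{corollary}\label{c3}
In the setting of Theorem \ref{t1} and for $j\ge\dim S$, the group $K'_j(R_q[G]/J;\Z/n)$ is the $j$-th Borel--Moore topological $K$-homology group of $\ol S(\C)$ with coefficients in $\Z/n$. In particular, these groups and the Euler characteristic of $\ol S(\C)$ depend only on the Morita class of $R_q[G]/J$.
\end{corollary}

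Comparisons of this kind are known in other settings. Feng and Tsygan \cite{FT} computed the cyclic homology of quantum groups for a formal parameter. Neshveyev and Tuset \cite{NT} proved that the $C^*$-algebras of compact quantum groups, and of a class of their homogeneous spaces, are $KK$-equivalent to the classical ones. On the algebraic side the usual tool is Quillen's theorem on filtered rings \cite{Q}. It does not compare $R_q[G]$ with $\C[G]$, because a $q$-commutation relation survives in an associated graded ring. Flatness of the deformation is not enough either, as the family of curves $xy=t$ shows.

We therefore construct a family over a curve which joins $\C[G]/\fa$ to $R_q[G]/\fa_q$, and prove that its $K'$-theory commutes with specialization. Section \ref{s3} shows that this property suffices; the main input there is Suslin's rigidity theorem. Section \ref{s4} proves the property for central quotients of a class of quantum cluster algebras. The argument is a noncommutative form of the deletion--contraction induction of \cite{LS,GLS}, which was applied to motives and vector bundles on commutative cluster varieties in \cite{Hl,LL}. For the $K$-theory of generalized Weyl algebras compare Hodges \cite{Ho}. Section \ref{s5} constructs the family by means of the dual canonical basis, starting from Kimura's factorization theorem \cite{Ki}. Section \ref{s6} glues the strata together and proves the theorems.

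The results have two limitations. We compare categories of finitely generated modules, and do not treat projective modules over singular factors. We also do not compare the higher groups integrally. Example \ref{ex} shows that Theorem \ref{t2} (ii), with its naturality, is false without finite coefficients.

\section{Previous results on spectra, canonical bases and cluster structures}\label{s2}

\subsection{Quantum function algebras}
We follow the conventions of \cite[\S2]{Y}; the coproduct there is that of \cite{L}. In this subsection $\KK$ is a field of characteristic $0$ and $q\in\KK^*$ is not a root of unity. The weight lattice, the dominant weights and the root lattice are $P$, $P^+$ and $Q$. The algebra $R=R_q[G]$ is spanned by the matrix coefficients $c_{\xi,u}$ of the modules $V(\la)$, $\la\in P^+$.

We say that $c_{\xi,u}$ has weight $(\nu,\mu)$ if $u\in V(\la)_\mu$ and $\xi\in(V(\la)_\nu)^*$. For elements $f,g$ of weights $(\nu,\mu)$ and $(\nu',\mu')$, set
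\[
\pr fg=\langle\nu,\nu'\rangle-\langle\mu,\mu'\rangle .
\]
Since $\nu-\mu\in Q$, this is an integer, and $\pr ff$ is even.

Let $R^+_\la$ consist of the $c_{\xi,u}$ with $u$ a highest weight vector of $V(\la)$, and $R^-_\la$ of those with $u$ a lowest weight vector of $V(-w_0\la)$. Put $R^\pm=\bigoplus_\la R^\pm_\la$. Then $R=R^-R^+$, and $R^-_\mu R^+_\la$ is the dual of $V(-w_0\mu)\otimes V(\la)$.

The annihilators of the Demazure modules
\[
V^+_w(\la)=U_+V(\la)_{w\la},\qquad V^-_w(\la)=U_-V(-w_0\la)_{-w\la}
\]
span ideals $I^\pm_w$ of $R^\pm$. The ideal of $R$ generated by $I^+_{w_+}$ and $I^-_{w_-}$ is
\[
I_\bw=I^+_{w_+}R^-+R^+I^-_{w_-}=R^-I^+_{w_+}+I^-_{w_-}R^+ ,
\]
where the two expressions agree by the $R$-matrix relations \cite[Lemma 2.2]{Y}.

Fix $\bw$. For $\la\in P^+$ let $c^\pm_\la\in R^\pm_\la$ be the element of weight $\pm(w_\pm\la,\la)$ in the dual canonical basis. It differs from the element $c^\pm_{w_\pm,\la}$ of \cite{Y} by a sign and a power of $q$. We have $c^\pm_\la c^\pm_\mu=c^\pm_{\la+\mu}$. By \cite[\S2.5]{Y}, for homogeneous $f$,
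\begin{equation}\label{normal}
c^+_\la f\equiv q^{\pr{c^+_\la}{f}}fc^+_\la,\qquad
c^-_\la f\equiv q^{-\pr{c^-_\la}{f}}fc^-_\la\pmod{I_\bw}.
\end{equation}
Let $R_\bw$ be the localization of $R/I_\bw$ at these elements. In it $c^\pm_\la$ is defined for all $\la\in P$. A prime ideal lies in the stratum $\bw$ if it contains $I_\bw$ and none of the $c^\pm_\la$. We give $W\times W$ the product Bruhat order.

\begin{theorem}[{\cite{J,HLT}, \cite[Theorems 2.1, 2.3, 3.1]{Y}}]\label{tJ}
{\rm(i)} The ideals $I_\bw$ are completely prime. Every prime ideal of $R$ lies in a unique stratum $\by$, and it contains $I_\bw$ if and only if $\by\le\bw$.

{\rm(ii)} The center $Z_\bw$ of $R_\bw$ is a Laurent polynomial ring on explicit generators of the form $c^-_\mu c^+_\la$. Every ideal of $R_\bw$ is generated by its intersection with $Z_\bw$.

{\rm(iii)} The map sending $\fq\in\Spec Z_\bw$ to the preimage of $\fq R_\bw$ in $R$ is a bijection onto the stratum $\bw$. For $\KK=\C$ the primitive ideals correspond to the maximal ideals $\fq$, and those in one stratum form a single torus orbit.
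\end{theorem}

For the statement about arbitrary ideals in (ii) see also \cite[Proposition II.3.8]{BG}. The classical counterpart is due to Kogan and Zelevinsky.

\begin{theorem}[{\cite{KZ}, \cite[Corollary 4.5]{Y}}]\label{tKZ}
The generators in Theorem \ref{tJ} {\rm(ii)}, taken at $q=1$, define a map from $G^\bw$ onto a torus, whose fibers are the symplectic leaves in $G^\bw$. The maximal torus of $G$ permutes the fibers transitively.
\end{theorem}

\subsection{The dual canonical basis}\label{s2.2}
Now let $\KK=\Q(q)$. Let $\BB\subset R$ be the basis dual to Lusztig's canonical basis of the modified quantized enveloping algebra. Its elements are homogeneous, and they are fixed by the involution $\ol f(x)=\ol{f(\ol x)}$.

Let $\Pi$ act on a tensor product of vectors of weights $\mu,\mu'$ by $q^{\langle\mu,\mu'\rangle}$. One checks on generators that the bar conjugate of the coproduct is $\Pi^{-1}\Delta^{\mathrm{op}}(\cdot)\Pi$. Therefore
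\begin{equation}\label{bar}
\ol{fg}=q^{-\pr fg}\,\ol g\,\ol f .
\end{equation}
We use the following facts.

(B1) The $\Z[q^{\pm1}]$-span of $\BB$ is a subring. It specializes to $R_q[G]$ at non-roots of unity and to $\C[G]$ at $q=1\in\C$; see \cite{K1,L2}.

(B2) The set $\BB^\pm_\la=\BB\cap R^\pm_\la$ is the basis of $R^\pm_\la$ dual to the canonical basis. The set $\BB\cap R^-_\mu R^+_\la$ is dual to the canonical basis of $V(-w_0\mu)\otimes V(\la)$. The latter is constructed from the quasi-$R$-matrix $\Theta\in U_-\wh\otimes U_+$. The transition matrix between $\BB\cap R^-_\mu R^+_\la$ and the products $b^-b^+$, for $b^-\in\BB^-_\mu$ and $b^+\in\BB^+_\la$, is unitriangular with off-diagonal entries in $q^{-1}\Z[q^{-1}]$. See \cite[Theorems 24.3.3 and 25.2.1]{L}.

(B3) Demazure modules are spanned by subsets of the canonical basis, compatibly with specialization \cite{K2}.

(B4) If $b\in\BB^\pm_\mu$ is not in $I^\pm_{w_\pm}$, then $bc^\pm_\la$ is congruent modulo $I^\pm_{w_\pm}$ to a power of $q$ times an element of $\BB^\pm_{\la+\mu}$. This is Kimura's theorem \cite[\S6]{Ki}, see also \cite[\S3]{KO}. It is stated there in the graded dual of $U_-$. Restriction of functionals embeds each $R^+_\mu$ in that dual, preserves the dual canonical bases, and preserves products up to powers of $q$. The case of $R^-$ is symmetric.

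(B5) The quantum minors $\Delta_{x\la,y\la}$, for $x,y\in W$ and $\la\in P^+$, lie in $\BB$ up to a sign and a power of $q$. They satisfy $\Delta_{x\la,y\la}\Delta_{x\mu,y\mu}=\Delta_{x(\la+\mu),y(\la+\mu)}$. See \cite[\S9]{BZ} and \cite[\S9.1]{KKKO}.

\subsection{Quantum cluster algebras}\label{s2.3}
A quantum seed $\Sigma$ consists of a lattice $L=\Z^N$ with an integral skew form $\omega$, a set of mutable indices, and a vector $b_k\in L$ for each mutable $k$. The other indices are frozen. One requires $\omega(b_k,e_j)=\delta_{kj}d_k$, with nonzero integers $d_k$ of equal sign. The $b_k$ are the columns of the exchange matrix, and they are linearly independent.

The quantum torus $\TT$ has a $\Z[v^{\pm1}]$-basis $X^a$, $a\in L$, with $X^aX^b=v^{\omega(a,b)}X^{a+b}$. Put $x_j=X^{e_j}$. Mutation at $k$ replaces $x_k$ by
\begin{equation}\label{exch}
x_k'=X^{-e_k+[b_k]_+}+X^{-e_k+[-b_k]_+}
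\end{equation}
and produces a quantum torus $\TT_k$. The upper quantum cluster algebra is $\UU(\Sigma)=\TT\cap\bigcap_k\TT_k$. It is unchanged by mutation \cite[Theorem 5.1]{BZ}.

Let $\TT^{(k)}$ be the span of the $X^a$ with $a_k=0$. Up to a monomial in $\TT^{(k)}$, the element $x_k'$ equals $P_{k,1}x_k^{-1}$, where $P_{k,1}=1+v^cX^{b_k}$ for some $c\in\Z$. Define $P_{k,j}$ by $(P_{k,1}x_k^{-1})^j=P_{k,j}x_k^{-j}$. By \cite[\S5]{BZ},
\begin{equation}\label{bound}
\TT\cap\TT_k=\bigoplus_{j\ge0}\TT^{(k)}x_k^j\ \oplus\ \bigoplus_{j>0}P_{k,j}\TT^{(k)}x_k^{-j}.
\end{equation}
These statements persist under flat extension of scalars.

\begin{theorem}[Goodearl--Yakimov \cite{GY}]\label{tGY}
Let $q=v^2\in\KK^*$ not be a root of unity. Then $R_\bw$ is the quantum cluster algebra, and also the upper quantum cluster algebra, over $\KK$ of a seed $\Sigma_\bw$ which does not depend on $\KK$ or $v$. Its exchange matrix is that of \cite{BFZ}, and its cluster variables are quantum minors. The frozen ones are $\Delta_{w_+\omega_i,\omega_i}$ and $\Delta_{\omega_i,w_-^{-1}\omega_i}$, where the $\omega_i$ are the fundamental weights.
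\end{theorem}

At $q=1$ the same minors are algebraically independent on $G^\bw$ \cite{BFZ}.

For a mutable index $s$, let $N(s)$ be the set of mutable $j$ with $(b_s)_j\ne0$. Call $s$ \emph{extreme} if these entries all have the same sign, that is, if $s$ is a sink or a source of the mutable quiver. We define \emph{recurrent} square exchange matrices inductively. The empty matrix is recurrent. A nonempty matrix is recurrent if, after a sequence of mutations, it has an extreme index $s$ such that deleting $s$ and deleting $\{s\}\cup N(s)$ both give recurrent matrices. A seed is recurrent if the mutable part of its exchange matrix is. This class contains the sink-recurrent seeds of \cite{GLS}.

\begin{theorem}[\cite{GLS}]\label{tGLS}
The seeds $\Sigma_\bw$ are recurrent.
\end{theorem}

Galashin, Lam and Sherman-Bennett prove that the seeds of all braid varieties, in all types, are sink-recurrent. The mutable part of $\Sigma_\bw$ is that of a double Bott--Samelson cell \cite{SW}. For the identification of the latter with the mutable part of a braid variety seed, see \cite[\S4.8, \S6]{CGGLSS} and \cite{CGGSSS}.

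\section{Specialization of $K'$-theory in one-parameter families}\label{s3}

\subsection{Statement of the comparison result}
Let $\La$ be the localization of $\C[t^{\pm1}]$ at the elements $t-\zeta$, where $\zeta$ runs over the roots of unity other than $1$. It is a principal ideal domain, and we denote its fraction field by $F$. Its residue fields are $\C_\tau=\La/(t-\tau)$, where $\tau=1$ or $\tau\in\C^*$ is not a root of unity. The letter $\tau$ always denotes such a number.

A \emph{family} is a left noetherian $\La$-algebra $A$ which is torsion free over $\La$. Its fibers are $A_\tau=A\otimes_\La\C_\tau$ and $A_F=A\otimes_\La F$.

The bounded derived category of $\md A$ is a module over the perfect complexes of $\La$-modules, so $K'(A)$ is a module over the ring spectrum $K(\La)$ \cite{BGT}. Derived specialization preserves boundedness, and induces maps
\[
\beta_\tau\colon K(\C_\tau)\otimes_{K(\La)}K'(A)\longrightarrow K'(A_\tau).
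\]
We call the family $A$ \emph{$K'$-flat} if all $\beta_\tau$ are equivalences.

\begin{proposition}\label{pcomp}
Let $A$ be a $K'$-flat family. Then specialization $K'_0(A)\to K'_0(A_\tau)$ is an isomorphism for all $\tau$. For all $n\ge2$ there are equivalences $K'(A_\tau)/n\simeq K'(A_1)/n$, natural with respect to surjections of $K'$-flat families.
\end{proposition}

\subsection{Proof of Proposition \ref{pcomp}}
All the spectra involved are connective, and $K_0(\La)=K_0(\C_\tau)=\Z$. So the source of $\beta_\tau$ has $\pi_0$ equal to $K'_0(A)$. This proves the first statement.

Let $\ol\La$ be the integral closure of $\La$ in an algebraic closure $\ol F$. It is the union of the Dedekind domains $\La_E=\ol\La\cap E$ over the finite extensions $E$ of $F$. Each of these has a localization sequence
\[
\bigoplus_{\mathfrak m}K(\C)\to K(\La_E)\to K(E),
\]
where $\mathfrak m$ runs over its maximal ideals. When $E$ is enlarged, the maps on the left hand terms are multiplications by ramification indices. Every $\mathfrak m$ acquires ramification indices divisible by $n^2$ in some extension. Hence the colimit of the left hand terms vanishes modulo $n$, and $K(\ol\La)/n\simeq K(\ol F)/n$.

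By Suslin's theorem \cite{Su}, $K(\C)/n\to K(\ol F)/n$ is an equivalence. Thus $K(\C)/n\to K(\ol\La)/n$ is an equivalence, and so is the map induced by any $\C$-algebra homomorphism $\ol\La\to\C$. Extend each map $\La\to\C_\tau$ to $\ol\La$, once and for all. Then
\[
\big(K(\ol\La)\otimes_{K(\La)}K'(A)\big)/n\longrightarrow
\big(K(\C_\tau)\otimes_{K(\La)}K'(A)\big)/n\simeq K'(A_\tau)/n
\]
is an equivalence for every $\tau$. It is natural in $A$, and its source does not depend on $\tau$. \qed

\subsection{Constructions which preserve $K'$-flatness}\label{s3.3}
Let $A$ and $A'$ be families. Let $M$ be an $(A',A)$-bimodule which is central over $\La$, flat over $A$ and finitely generated over $A'$. Then the exact functor $M\otimes_A-$ commutes with derived specialization, so it is compatible with the maps $\beta_\tau$. Restriction along surjections and Ore localization are functors of this type.

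This gives a \emph{two out of three rule}. Suppose that two such functors with zero composite induce a cofiber sequence of $K'$-spectra, both for three families and for their fibers at each $\tau$. If two of the families are $K'$-flat, then so is the third. The same reasoning applies to cocartesian squares.

\begin{lemma}\label{lcons}
{\rm(i)} If $D$ is a finitely generated commutative $\C$-algebra, then $D\otimes\La$ is $K'$-flat.

{\rm(ii)} If $A$ is $K'$-flat and $\sigma$ is a $\La$-algebra automorphism, then $A[x^{\pm1};\sigma]$ is $K'$-flat.

{\rm(iii)} Let $I,J$ be ideals of a family $A$ with $IJ$ nilpotent. If $A/I$, $A/J$ and $A/(I+J)$ are $K'$-flat families, then $A$ is $K'$-flat.
\end{lemma}

\begin{proof}
(i) Homotopy invariance and the localization sequence for $\C[t]\to\La$ show that $K(\La)\otimes_{K(\C)}K'(D)\to K'(D\otimes\La)$ is an equivalence. Under it $\beta_\tau$ becomes the identity of $K'(D)$.

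(ii) The map $K'(A)\to K'(A[x;\sigma])$ is an equivalence \cite[\S6]{Q}. Localization and d\'evissage give a cofiber sequence $K'(A)\to K'(A[x;\sigma])\to K'(A[x^{\pm1};\sigma])$. Both facts also hold for the fibers.

(iii) Let $\mathcal S\subseteq\md A$ be the Serre subcategory of modules killed by a power of $J$. By localization and d\'evissage, the cofiber of $K'(A/J)\to K'(A)$ is the $K$-theory of $(\md A)/\mathcal S$. In the same way, the cofiber of $K'(A/(I+J))\to K'(A/I)$ is the $K$-theory of the image of $\md A/I$ in that quotient.

This image is a full subcategory closed under subquotients and finite sums. Every object of the quotient has a finite filtration with factors in it, because $IJ$ is nilpotent. By d\'evissage the two cofibers agree. So the square of restriction maps is cocartesian, and the same holds for the fibers.
\end{proof}

\section{$K'$-flatness of central quotients of quantum cluster algebras}\label{s4}

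\subsection{Statement of the flatness result}
Let $m$ be a positive integer. Extend the scalars of \S\ref{s2.3} to $\La$ by $v=t^m$, keeping the notation $\TT$ and $\UU(\Sigma)$. The extreme coefficients of the polynomials $P_{k,j}$ are units. So \eqref{bound} shows that
\begin{equation}\label{sat}
\UU(\Sigma)=\UU(\Sigma)_F\cap\TT .
\end{equation}
In particular, the fiber of $\UU(\Sigma)$ at $\tau=1$ is commutative.

Let $\Ga$ be a sublattice of the radical of $\omega$ whose elements are supported on frozen indices. The $X^\gamma$, $\gamma\in\Ga$, span a central subalgebra $\La[\Ga]$ of $\UU(\Sigma)$, which is unaffected by mutation. Call an ideal of $\La[\Ga]$ \emph{admissible} if it is generated by the image of an ideal of $\C[\Ga]$ under $\gamma\mapsto v^{\varphi(\gamma)}X^\gamma$, for some homomorphism $\varphi\colon\Ga\to\Z$.

\begin{theorem}\label{tcl}
Let $\Sigma$ be a recurrent seed, and let $m$ be sufficiently divisible in terms of $\Sigma$ and $\Ga$. Then $\UU(\Sigma)/\fj\,\UU(\Sigma)$ is a $K'$-flat family for every admissible ideal $\fj$ of $\La[\Ga]$.
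\end{theorem}

\subsection{Torsion modules over generalized Weyl algebras}
Let $B$ be a family with a $\La$-algebra automorphism $\sigma$. Assume that $B_1$ is commutative and that $\sigma$ acts trivially on it. Let $h\in B$ be a central unit with $\sigma(h)=ph$, where $p=t^e$ and $e\neq0$. Put $a=1-h$.

The generalized Weyl algebra $H=B(\sigma,a)$ is generated by $B$, $x$ and $x^-$, subject to
\[
xb=\sigma(b)x,\quad x^-b=\sigma^{-1}(b)x^-,\quad x^-x=a,\quad xx^-=\sigma(a).
\]
It is left noetherian and free over $B$. The bimodule $H/Hx=\bigoplus_{j\ge0}(x^-)^j(B/aB)$ defines an exact functor $\Phi=(H/Hx)\otimes_{B/aB}-$. It takes values in the \emph{$x$-torsion} modules, those in which every element is killed by a power of $x$.

\begin{lemma}\label{lW}
The functor $\Phi$ induces an equivalence from $K'(B/aB)$ to the $K$-theory of the finitely generated $x$-torsion $H$-modules. The same holds for each fiber.
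\end{lemma}

\begin{proof}
Localization at the nonzero elements of $\La$ and d\'evissage express both sides in terms of the fibers over $F$ and over the fields $\C_\tau$. So it suffices to treat the fibers.

At $\tau=1$ the algebra is commutative. By d\'evissage the torsion modules have the $K$-theory of $H_1/xH_1=(B_1/aB_1)[x^-]$, and $\Phi$ is extension of scalars to this polynomial ring. The claim follows from homotopy invariance.

In all other fibers $p$ is not a root of unity. Let $M$ be an $x$-torsion module. We have
\[
(x^-)^jx^j=\prod_{i=0}^{j-1}(1-p^{-i}h),
\]
so $M=\bigoplus_{i\ge0}M_i$, where $h$ acts on $M_i$ by $p^i$. Moreover $xM_i\subseteq M_{i-1}$ and $x^-M_i\subseteq M_{i+1}$, with $M_{-1}=0$. Both $xx^-$ on $M_i$ and $x^-x$ on $M_{i+1}$ act by $1-p^{i+1}\ne0$. Thus $x^-\colon M_i\to M_{i+1}$ is bijective for all $i\ge0$, and $M=\Phi(M_0)$. Hence $\Phi$ is an equivalence of categories.
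\end{proof}

\subsection{Localizations of $\UU(\Sigma)$}
For a set $I$ of mutable indices, let $\Sigma^I$ be the seed obtained by freezing $I$.

\begin{lemma}\label{lloc}
{\rm(i)} The powers of $\prod_{k\in I}x_k$ form an Ore set in $\UU(\Sigma)$, and the localization is $\UU(\Sigma^I)$.

{\rm(ii)} Let $s$ be mutable with $N(s)=\emptyset$, and let $\Sigma_0$ be the seed obtained by deleting the index $s$. Then
\[
\UU(\Sigma)=\UU(\Sigma_0)(\sigma,P_{s,1}),
\]
where $x=x_s$ and $\sigma$ is conjugation by $x_s$.
\end{lemma}

\begin{proof}
(i) The $x_k$ quasi-commute, so we may assume that $I=\{k\}$. Let $f\in\UU(\Sigma^I)$. For large $j$ the elements $x_k^jf$ and $fx_k^j$ involve no negative powers of $x_k$, so they lie in $\TT_k$ by \eqref{bound}. They also lie in $\TT_l$ for $l\ne k$, since $x_k\in\TT_l$. Thus they lie in $\UU(\Sigma)$. As $x_k$ is a unit of $\UU(\Sigma^I)$, the claim follows.

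(ii) Put $B=\UU(\Sigma_0)\subseteq\TT^{(s)}$. No $b_k$ involves $e_s$, so $\UU(\Sigma^{\{s\}})=\bigoplus_jBx_s^j$. By \eqref{bound},
\[
\UU(\Sigma)=\bigoplus_{j\ge0}Bx_s^j\ \oplus\ \bigoplus_{j>0}\big(B\cap P_{s,j}\TT^{(s)}\big)x_s^{-j}.
\]
It remains to show that $B\cap P_{s,j}\TT^{(s)}=P_{s,j}B$.

Let $P_{s,j}g\in B$ with $g\in\TT^{(s)}$, and let $k\neq s$ be mutable. Write $g=\sum_i g_ix_k^i$ with $g_i\in\TT^{(s)}\cap\TT^{(k)}$. The element $P_{s,j}$ does not involve $x_k$, so $P_{k,i}$ divides $P_{s,j}g_{-i}$ for all $i>0$.

The algebra $\TT^{(s)}\cap\TT^{(k)}$ is free over its central subalgebra $\La[X^{\pm b_s},X^{\pm b_k}]$. In that subalgebra $P_{k,i}$ and $P_{s,j}$ are polynomials in different variables with unit extreme coefficients. Hence $P_{s,j}$ is regular modulo $P_{k,i}$, and $P_{k,i}$ divides $g_{-i}$. By \eqref{bound}, $g\in B$.
\end{proof}

\subsection{Proof of Theorem \ref{tcl}}
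We argue by induction on the number of mutable indices. Set $\UU=\UU(\Sigma)$ and $A=\UU/\fj\,\UU$.

Suppose first that there are no mutable indices. The saturation $\Ga'$ of $\Ga$ in $L$ also lies in the radical of $\omega$. If $m$ is divisible by $|\Ga'/\Ga|$, then $m\varphi$ extends to $\Ga'$. Rescaling the $X^\gamma$, $\gamma\in\Ga'$, by the corresponding powers of $t$ gives $\La[\Ga']/\fj\La[\Ga']\cong D\otimes\La$, with $D$ commutative and finitely generated. Since $L/\Ga'$ is free, $A$ is an iterated skew Laurent extension of this ring. Lemma \ref{lcons} (i) and (ii) apply. The induction reaches only finitely many such cases, so one value of $m$ serves for all of them.

In general, mutate so that there is an index $s$ as in the definition of recurrence. Put $x=x_s$ and $y=\prod_{j\in N(s)}x_j$. Since $s$ is extreme, \eqref{exch} expresses $x_s'x$ as the sum of a frozen monomial and an element of $\UU y$. Thus
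\begin{equation}\label{comax}
\UU x+\UU y=\UU .
\end{equation}
The elements $x$ and $y$ quasi-commute. So a nonzero $\UU$-module which is both $x$-torsion and $y$-torsion would contain a nonzero element killed by both. By \eqref{comax} there is no such module.

By Lemma \ref{lloc} (i), $A[x^{-1}]$ is the algebra attached to $\Sigma^{\{s\}}$ and $\fj$. It is a $K'$-flat family by induction.

Let $\Sigma_0$ be obtained by freezing $N(s)$ and deleting $s$, and put $B=\UU(\Sigma_0)/\fj\,\UU(\Sigma_0)$. This is a family by induction. By Lemma \ref{lloc},
\[
H:=A[y^{-1}]=B(\sigma,a),\qquad a=1+v^cX^{b_s}.
\]
The hypotheses of Lemma \ref{lW} hold, since $\omega(b_s,e_j)=\delta_{sj}d_s$.

In $\Sigma_0$ the vector $b_s$ is supported on frozen indices and lies in the radical of the form. It is independent of $\Ga$, because $d_s\ne0$. The ideal $(\fj,a)$ of $\La[\Ga\oplus\Z b_s]$ is admissible, with $\varphi(b_s)=c$. So $B/aB$ is a $K'$-flat family by induction.

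An $A$-module whose localizations at $x$ and at $y$ both vanish is zero. Therefore $A$ embeds in $A[x^{-1}]\times H$, and a left ideal of $A$ is determined by its two localizations. Hence $A$ is a family.

Let $M$ be an $x$-torsion $A$-module. The kernel and cokernel of $M\to M[y^{-1}]$ are both $x$-torsion and $y$-torsion, so they vanish. Thus the $x$-torsion modules over $A$ and over $H$ form the same category. The localization theorem and Lemma \ref{lW} give a cofiber sequence
\[
K'(B/aB)\xrightarrow{\ \Phi\ }K'(A)\longrightarrow K'(A[x^{-1}]).
\]
The same argument gives such a sequence in each fiber. By the two out of three rule, $A$ is $K'$-flat. \qed

\section{A flat family through every prime ideal of $R_q[G]$}\label{s5}

\subsection{Statement of the result}
From now on $v=t^m$ and $q=v^2$, with $m$ to be fixed in \S\ref{s6.2}. Let $\OO$ be the $\La$-span of $\BB$. By (B1), $\OO_1=\C[G]$. For $\tau\ne1$ the fiber $\OO_\tau$ is the quantum function algebra with parameter $\tau^{2m}$.

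The algebra $\OO$ is a family. Indeed, by (B2) it is generated by $R^\pm\cap\OO$. Cartan multiplication is surjective in every fiber, so $\OO$ is generated by the finitely many matrix coefficients of the fundamental modules. Their $R$-matrix relations have coefficients in $\La$, with powers of $q$ as leading coefficients. As in the proof of \cite[Theorem I.8.18]{BG}, these relations give a filtration whose associated graded ring is a factor of a quantum affine space over $\La$. So $\OO$ is noetherian.

Rescale the basis by
\[
\wh b=v^{\pr bb/2}\,b,
\]
and let $\VV=\bigoplus_{b\in\BB}\C\,\wh b$. Then $\OO=\VV\otimes\La$, and $\VV$ is identified with every fiber $\OO_\tau$. Call a subspace $\fa\subseteq\VV$ a \emph{constant ideal} if $\fa\otimes\La$ is an ideal of $\OO$. We then write $\OO/\fa$ for the quotient, which is a family with fibers $\OO_\tau/\fa$. Sums and intersections of constant ideals are constant ideals.

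\begin{proposition}\label{pfam}
The Poisson prime ideals of $\OO_1=\C[G]$ are constant ideals. For every $\tau\ne1$ the same subspaces of $\VV$ are exactly the prime ideals of $\OO_\tau$. The ideals of the closures of the leaves in $G^\bw$ correspond to the primitive ideals in the stratum $\bw$.
\end{proposition}

\subsection{Multiplication by Joseph's normal elements}
Fix $\bw$, and work over the generic fiber.

\begin{lemma}\label{lbasis}
{\rm(i)} The ideal $I_\bw$ is spanned by a subset of $\BB$.

{\rm(ii)} Let $\BB_\bw$ be the resulting basis of $R/I_\bw$. Then $c^-_\mu bc^+_\la\in\BB_\bw$ for all $b\in\BB_\bw$ and $\la,\mu\in P^+$.
\end{lemma}

\begin{proof}
(i) By (B3), $V^-_{w_-}(\mu)\otimes V^+_{w_+}(\la)$ is spanned by tensor products of canonical basis elements. It is stable under $\Theta\in U_-\wh\otimes U_+$. So it is spanned by a subset of the canonical basis of the tensor product, and its annihilator in $R^-_\mu R^+_\la$ is spanned by a subset of $\BB$. The sum of these annihilators is $I_\bw$.

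(ii) By (i), the bar involution descends to $R/I_\bw$. By \eqref{normal} and \eqref{bar} it commutes there with $f\mapsto fc^+_\la$ and with $f\mapsto c^-_\mu f$. Hence the powers of $q$ in (B4) are trivial for the products $b^+c^+_\la$ and $c^-_\mu b^-$. The map $f\mapsto c^-_\mu fc^+_\la$ therefore sends each product $b^-b^+$ to another such product or to $0$.

By (B2), these products span the same $\Z[q^{-1}]$-module $\mathcal L$ as $\BB_\bw$. Modulo $q^{-1}\mathcal L$ they are the elements of $\BB_\bw\cup\{0\}$. So $c^-_\mu bc^+_\la$ lies in $b'+q^{-1}\mathcal L$ for some $b'\in\BB_\bw\cup\{0\}$. It is bar invariant, so it equals $b'$. It is nonzero since $R/I_\bw$ is a domain.
\end{proof}

Let $\rho$ be the sum of the fundamental weights, and put $c_\bw=c^-_\rho c^+_\rho$. By Lemma \ref{lbasis}, both $I_\bw$ and $I_\bw+c_\bw R$ are spanned by subsets of $\BB$. They define constant ideals $\fI_\bw\subseteq\fc_\bw$, and $\fc_\bw$ generates the ideal $c_\bw(\OO/\fI_\bw)$ of $\OO/\fI_\bw$. Put
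\[
\RR_\bw=(\OO/\fI_\bw)[c_\bw^{-1}].
\]
This algebra has the $\La$-basis $\BB^\circ_\bw$ formed by the elements $c^-_\mu bc^+_\la$ with $b\in\BB_\bw$ and $\la,\mu\in P$.

By (B2) and (B3), the fibers of $\RR_\bw$ over $F$ and at $\tau\ne1$ are the algebras $R_\bw$. Its fiber at $\tau=1$ is the coordinate ring of the scheme-theoretic intersection of $B_+w_+B_+$ and $B_-w_-B_-$. That intersection is transversal, so the fiber is $\C[G^\bw]$. In particular, all fibers are domains.

Let $\Ga_\bw\subseteq\BB^\circ_\bw$ be the set of central elements of the form $c^-_\mu c^+_\la$.

\begin{lemma}\label{lfree}
The set $\Ga_\bw$ is a group. Multiplication by it permutes the rescaled basis $\{\wh b\mid b\in\BB^\circ_\bw\}$ freely.
\end{lemma}

\begin{proof}
Let $z=c^-_\mu c^+_\la\in\Ga_\bw$. By \eqref{normal}, centrality means that $\pr{c^+_\la}f=\pr{c^-_\mu}f$ for all homogeneous $f$. We also have $\pr{c^+_\la}{c^+_\la}=\pr{c^-_\mu}{c^-_\mu}=0$. So the two factors of $z$ commute, $\pr zz=0$, and $\pr zf=2\pr{c^+_\la}f$.

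For $b\in\BB^\circ_\bw$ put $b'=c^-_\mu bc^+_\la\in\BB^\circ_\bw$. Then $zb=v^{\pr zb}b'$ by \eqref{normal}, and $\pr{b'}{b'}=\pr bb+2\pr zb$. Hence $z\wh b=\wh{b'}$.

Taking $b\in\Ga_\bw$ shows that $\Ga_\bw$ is closed under products, and $z^{-1}=c^-_{-\mu}c^+_{-\la}$. The action is free since $\RR_\bw$ is a domain.
\end{proof}

By Theorem \ref{tJ} (ii), $\Ga_\bw$ is a lattice, and it spans the center of every fiber of $\RR_\bw$ other than the one at $\tau=1$. Let $\VV_\bw$ be the $\C$-span of the rescaled basis in Lemma \ref{lfree}. Then
\begin{equation}\label{const}
\RR_\bw=\VV_\bw\otimes\La,\qquad \VV_\bw\ \text{is a free $\C[\Ga_\bw]$-module},
\end{equation}
and the map $\OO\to\RR_\bw$ is the extension of scalars of a $\C$-linear map $\VV\to\VV_\bw$.

\subsection{Proof of Proposition \ref{pfam}}
For a prime ideal $\fq$ of $\C[\Ga_\bw]$, let $\fp(\bw,\fq)\subseteq\VV$ be the preimage of $\fq\VV_\bw$. By \eqref{const}, $\fp(\bw,\fq)\otimes\La$ is the kernel of $\OO\to\RR_\bw/\fq\RR_\bw$. So $\fp(\bw,\fq)$ is a constant ideal, and in each fiber it is the kernel of the corresponding map.

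For $\tau\ne1$, Theorem \ref{tJ} (iii) shows that these are exactly the prime ideals of $\OO_\tau$. The primitive ones are those with $\fq$ maximal.

For $\tau=1$, Theorem \ref{tKZ} says that the fibers of $G^\bw\to\Spec\C[\Ga_\bw]$ are the symplectic leaves. This map is smooth by equivariance, and it is surjective with irreducible fibers. A closed Poisson subvariety of $G^\bw$ is a union of leaves. Hence the Poisson prime ideals of $\C[G^\bw]$ are exactly the ideals $\fq\,\C[G^\bw]$.

Every irreducible closed Poisson subvariety of $G$ meets exactly one $G^\bw$ in a dense subset. So the $\fp(\bw,\fq)$ are exactly the Poisson prime ideals of $\C[G]$. The maximal ideals $\fq$ give the closures of the leaves. \qed

\section{The $K$-theory of the prime factors of $R_q[G]$}\label{s6}

\subsection{The strata as families of cluster algebras}
Theorem \ref{tGY} identifies $(\RR_\bw)_F$ with $\UU(\Sigma_\bw)_F$. We need this identification over $\La$.

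\begin{lemma}\label{lint}
We have $\RR_\bw=\UU(\Sigma_\bw)$. Every $z\in\Ga_\bw$ has the form $\pm v^kX^\gamma$, where $k\in\Z$, and $\gamma$ lies in the radical of $\omega$ and is supported on frozen indices.
\end{lemma}

\begin{proof}
By \eqref{sat}, the first claim amounts to $\RR_\bw=(\RR_\bw)_F\cap\TT$. The initial cluster variables lie in $\RR_\bw$ by (B5). Let $\mathcal P\subseteq\RR_\bw$ be the $\La$-span of their monomials with nonnegative exponents. These monomials are linearly independent in every fiber: for $\tau\neq1$ by Theorem \ref{tGY}, and for $\tau=1$ by \cite{BFZ}. So $\RR_\bw\cap\mathcal P_F=\mathcal P$.

Let $f\in(\RR_\bw)_F$, and choose such a monomial $\mathfrak m$ with $\mathfrak mf\in\mathcal P_F$. Then $f\in\TT$ if and only if $\mathfrak mf\in\mathcal P$, that is, if and only if $\mathfrak mf\in\RR_\bw$. The fibers of $\RR_\bw$ are domains in which $\mathfrak m\ne0$. So the last condition is equivalent to $f\in\RR_\bw$. This proves the first claim.

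An element $z\in\Ga_\bw$ is a unit of $\TT_F$, so $z=uX^\gamma$ with $u\in F^*$. Applying \eqref{bound} to $z$ and $z^{-1}$ shows that $\gamma$ is supported on frozen indices. It lies in the radical because $z$ is central.

Put $\Delta_\mu=\Delta_{\mu,w_-^{-1}\mu}$. By Theorem \ref{tGY} and (B5), $X^\gamma=\pm v^jc^+_\la\Delta_\mu\Delta_{\mu'}^{-1}$ for some $j\in\Z$, $\la\in P$ and $\mu,\mu'\in P^+$. Thus
\[
z\Delta_{\mu'}=\pm uv^j\,c^+_\la\Delta_\mu .
\]
By (B5) and Lemma \ref{lbasis}, both $z\Delta_{\mu'}$ and $c^+_\la\Delta_\mu$ lie in $\BB^\circ_\bw$ up to a sign and a power of $v$. Hence $u=\pm v^k$.
\end{proof}

\subsection{Gluing the strata}\label{s6.2}
By Lemma \ref{lint}, $z\mapsto\gamma$ embeds $\Ga_\bw$ in the frozen part of the radical of $\omega$. The factor $\pm v^k$ depends multiplicatively on $z$. So every ideal $\fq$ of $\C[\Ga_\bw]$ generates an admissible ideal.

We now fix $m$ so divisible that Theorem \ref{tcl} applies to all the pairs $(\Sigma_\bw,\Ga_\bw)$. This is possible by Theorem \ref{tGLS}, since these pairs are finite in number and do not depend on $m$. Then
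\begin{equation}\label{strat}
\RR_\bw/\fq\RR_\bw\ \text{ is $K'$-flat for all $\bw$ and all ideals $\fq\subseteq\C[\Ga_\bw]$.}
\end{equation}

\begin{theorem}\label{tflat}
The family $\OO/\fa$ is $K'$-flat for every constant ideal $\fa$.
\end{theorem}

\begin{proof}
For a lower set $\Omega\subseteq W\times W$, let $\fI_\Omega=\bigcap_{\by\in\Omega}\fI_\by$. We prove by induction on $|\Omega|$ that the theorem holds whenever $\fa\otimes\La$ contains a power of $\fI_\Omega\otimes\La$. For $\Omega=\emptyset$ the ring is zero. For $\Omega=W\times W$ the condition is vacuous, since $I_{(w_0,w_0)}=0$.

Let $\bw$ be maximal in $\Omega$, and put $\Omega'=\Omega\setminus\{\bw\}$. The product of $\fI_\bw$ and $\fI_{\Omega'}$ is nilpotent in $\OO/\fa$. The constant ideals $\fa+\fI_{\Omega'}$ and $\fa+\fI_\bw+\fI_{\Omega'}$ are covered by the induction. By Lemma \ref{lcons} (iii), it suffices to treat $\fa+\fI_\bw$. So we assume that $\fa\supseteq\fI_\bw$.

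The element $c_\bw$ is normal modulo $\fI_\bw$. Localization and d\'evissage give a cofiber sequence
\begin{equation}\label{glue}
K'\big(\OO/(\fa+\fc_\bw)\big)\longrightarrow K'(\OO/\fa)\longrightarrow K'(\RR_\bw/\RR_\bw\fa),
\end{equation}
and likewise in each fiber. Here $\RR_\bw\fa$ is a two-sided ideal because $\RR_\bw$ is noetherian. The quotient by it is torsion free over $\La$, being a localization of $\OO/\fa$. We show that both outer families are $K'$-flat.

By Theorem \ref{tJ} (i), a prime ideal of $\OO_F$ containing $\fc_\bw$ lies in a stratum $\by<\bw$. Such a $\by$ belongs to $\Omega'$. Hence $\fc_\bw\otimes F$ contains a power of $\fI_{\Omega'}\otimes F$. Since $\OO/\fc_\bw$ is torsion free, the same is true over $\La$. So the first family in \eqref{glue} is $K'$-flat by induction.

Choose a basis of the free $\C[\Ga_\bw]$-module $\VV_\bw$ in \eqref{const}. Let $\fq\subseteq\C[\Ga_\bw]$ be the ideal generated by the coordinates of the images of the elements of $\fa$. Then $\RR_\bw\fa\subseteq\fq\RR_\bw$.

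By Theorem \ref{tJ} (ii), the ideal $(\RR_\bw\fa)_F$ is generated by an ideal $\fq'$ of $F[\Ga_\bw]$. The coordinates of its elements lie in $\fq'$, so $\fq\subseteq\fq'$. Thus $\RR_\bw\fa$ and $\fq\RR_\bw$ agree over $F$. As $\RR_\bw/\RR_\bw\fa$ is torsion free, they are equal. So the third family in \eqref{glue} is $K'$-flat by \eqref{strat}.

The two out of three rule completes the induction.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{t2}]
Choose $\tau$ such that $\tau^{2m}$ is the given complex parameter, and let $f\mapsto f_q$ be the identification $\OO_1=\VV=\OO_\tau$. The first assertion is Proposition \ref{pfam}.

A radical Poisson ideal $\fa$ is a finite intersection of Poisson prime ideals, so it is a constant ideal. By Theorem \ref{tflat}, $\OO/\fa$ is a $K'$-flat family with fibers $\C[G]/\fa$ and $R_q[G]/\fa_q$. Proposition \ref{pcomp} gives the isomorphism in (i), the equivalence in (ii), and their naturality. For $\fb\supseteq\fa$, the module $\OO/\fb$ is free over $\La$. So its class specializes to the classes of $\C[G]/\fb$ and $R_q[G]/\fb_q$.
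\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Apply Theorem \ref{t2} to the ideal $\fa$ of $\ol S$. Then $\fa_q\in\Prim_\bw R_q[G]$. By Theorem \ref{tJ} (iii), an automorphism of $R_q[G]$ carries $\fa_q$ to $J$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c3}]
Let $Y$ be a quasi-projective complex variety of dimension $d$. The natural map from $K'_j(Y;\Z/n)$ to Borel--Moore topological $K$-homology with coefficients in $\Z/n$ is an isomorphism for $j\ge d$. For smooth $Y$ this is the Quillen--Lichtenbaum comparison, a consequence of the norm residue theorem \cite{PW,V}. The general case follows by induction on $d$, from the localization sequence of a smooth dense open subset.

Take $Y=\ol S$ and apply Theorem \ref{t1}. For an odd prime $n$, the Atiyah--Hirzebruch spectral sequence shows that the dimensions of these groups in an even and an odd degree differ by the Euler characteristic of $\ol S(\C)$. Finally, $K'$ is a Morita invariant.
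\end{proof}

\begin{example}\label{ex}
Let $G=SL_2$ with simple reflection $s$, and let $\bw=(s,1)$. The cofiber of
\[
K'(R_q[G]/I_{(1,1)})\to K'(R_q[G]/I_\bw)
\]
is $K'(R_\bw)$. Here $R_\bw$ is the quantum torus with the relation $ac=qca$. The classical cofiber is the $K$-theory of $G^\bw=(\C^*)^2$. The exact sequence of a skew Laurent extension gives
\[
K'_1(R_\bw)\cong(\C^*/q^{\Z})\oplus\Z^2,\qquad K'_1(G^\bw)\cong\C^*\oplus\Z^2 .
\]
The torsion subgroups are $(\Q/\Z)^2$ and $\Q/\Z$, so these groups are not isomorphic. Hence no family of equivalences of the integral spectra in Theorem \ref{t2} can be natural with respect to inclusions of ideals.
\end{example}

\end{document}
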